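\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\pat}{\partial_t}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\trho}{\tilde\rho}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{teo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title{Finite time singularities near the stable equilibrium\\ of a confined porous medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

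\begin{document}
\maketitle

\begin{abstract}
We prove that smooth solutions of the unforced incompressible porous medium equation in a strip can blow up in finite time from stably stratified data. The linear stable stratification has smooth perturbations, arbitrarily small in $W^{1,\infty}$, that become singular in an arbitrarily short time. The level curves of these data are graphs of arbitrarily small amplitude and slope, so the global existence theorem for the confined Muskat problem has no analogue for diffuse interfaces. The main new ingredient is a control theorem: perturbations of the datum that are small in $W^{1,\infty}$ can impose on a fluid particle, with any accuracy, any strain that contracts the level curve through it fast enough.
\end{abstract}

\section{Introduction}

We consider an incompressible fluid of variable density that moves through a porous layer $S=\RR\times(-l,l)$ with impermeable walls. With the physical constants set to one, Darcy's law and the conservation of mass read
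\begin{equation}\label{ipm}
\pat\rho+u\cdot\nabla\rho=0,\qquad u=-\nabla p-\rho e_2,\qquad \dv u=0,\qquad u_2|_{x_2=\pm l}=0 .
\end{equation}
This is the incompressible porous medium (IPM) equation. A density is in the (Rayleigh--Taylor) stable regime if it decreases with height. The question behind this work is whether a stable configuration that is nearly flat can lose its regularity.

When $\rho$ takes two values, separated by a graph $x_2=f(x_1,t)$, system \eqref{ipm} is the confined Muskat problem. Steep stable interfaces can overturn \cite{CCFGL,CGO} and, in the plane, can lose smoothness afterwards \cite{CCFG}. Flat ones are much better behaved. Granero-Belinch\'on \cite{G} proved that there is a global Lipschitz solution in the strip if the amplitude and the slope of $f$ are small in terms of the depth. In the plane, slope less than one gives global Lipschitz solutions \cite{CCGS} and even classical ones \cite{Cam}. The small slope singularities of Zlato\v s \cite{Zl} require an interface that touches a wall.

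For smooth densities, local existence goes back to \cite{CGOr}. The equilibrium $\rho=-x_2$ is asymptotically stable under perturbations that are small in high Sobolev norms \cite{El,CCL}, and the required regularity has been lowered to $H^m$ with $m>2$ \cite{BJPW,BMN}. At the endpoint, the problem is ill-posed near this equilibrium in $H^2$ \cite{BCM} and mildly ill-posed in $W^{1,\infty}$ \cite{XY}. These endpoint results do not produce a singularity from smooth data.

Away from the stable regime, Kiselev and Yao \cite{KY} obtained unbounded growth of derivatives. C\'ordoba and Mart\'inez-Zoroa \cite{CM} constructed singularities with a spatially smooth source by a cascade of oscillations, and Alp\"oge, Buckmaster and Coiculescu \cite{ABC} made the source smooth in space and time. After the construction \cite{OAI} for the Euler equations, Zheng \cite{Zh} and Dai \cite{Dai} removed the source. Their densities live on the torus, so they are not monotone in $x_2$. To our knowledge, no smooth stably stratified datum was known to become singular.

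We call a density \emph{admissible} if $\rho=\kappa_0+\kappa x_2+\trho$, where $\kappa_0,\kappa$ are constants, $\trho\in H^\infty(S)=\bigcap_kH^k(S)$, and $\partial_2^{2j}\trho=0$ on the walls for all $j\geq0$. These are the boundary conditions used in \cite{CCL}. We prove the following.

\begin{teo}\label{main}
Let $\rho_*=-x_2$ or, more generally, let $\rho_*$ be any admissible density, and let $\epsilon>0$. For every sufficiently small $T>0$ there is an admissible $\rho_0$ with
$$
\rho_0-\rho_*\in H^\infty(S),\qquad \|\rho_0-\rho_*\|_{W^{1,\infty}(S)}\leq\epsilon,
$$
such that the solution of \eqref{ipm} with datum $\rho_0$ is smooth on $[0,T)$ and
$$
\lim_{t\to T}\|\nabla\rho(t)\|_{L^\infty(S)}=\infty .
$$
As $t\to T$, the density converges in $C^\alpha$ for every $\alpha<1$. Its limit is smooth except at one interior point, where it is not Lipschitz.
\end{teo}

If $\rho_*=-x_2$ and $\epsilon<1$, then $\partial_2\rho_0\leq-1+\epsilon$ everywhere. Every level curve of $\rho_0$ is then a graph that stays within $\epsilon$ of a horizontal line and has slope at most $\epsilon/(1-\epsilon)$. The same phenomenon occurs next to every Muskat interface.

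\begin{cor}\label{muskat}
Let $\rho_->\rho_+$, and let $f_0\in W^{1,\infty}(\RR)$ with $\|f_0\|_{L^\infty}<l$. The density equal to $\rho_-$ below the graph of $f_0$ and to $\rho_+$ above it is the limit in $L^1_{loc}$ of admissible densities $\rho_{0,n}$ with the following properties: $\partial_2\rho_{0,n}<0$; the level curves of $\rho_{0,n}$ are graphs with slope at most $\|f_0'\|_{L^\infty}+1/n$; and the solution with datum $\rho_{0,n}$ blows up before time $1/n$.
\end{cor}

Compared with the results above, there are three points to note:
\begin{enumerate}
\item The quantities that guarantee global existence for a sharp interface in \cite{G}, amplitude and slope, give no lower bound at all for the lifespan of a diffuse one.
\item The singularity needs no source, no contact with the walls and no unstable region in the datum.
\item The regularity in Theorem \ref{main} cannot be raised. The norm cannot be replaced by that of $C^{1,\alpha}\cap L^2$ or of $H^m$ with $m>2$, because the existence time is bounded below on bounded sets of those spaces.
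\end{enumerate}
Our solutions overturn before they blow up. We do not know whether a smooth solution can become singular while $\partial_2\rho\leq0$ persists, or whether $W^{1,\infty}$ can be replaced by $H^2$. We also do not decide whether a sharp interface of bounded slope can form a corner away from the walls.

The proof has two parts. The first is the control theorem (Proposition \ref{control}), which is the main novelty. Accumulating strain from many small pieces at separated scales is an idea of Bourgain and Li \cite{BL}, used for IPM in \cite{BCM}. Here we show that the whole time dependence of the strain can be prescribed, by an approximation argument of Runge type.

The second part is a cascade, whose mechanism is not ours. The iteration of waves is due to \cite{CM}. The use of a one-sided bound for the pressure Hessian comes from \cite{OAI}. Identity \eqref{gain} below, the asymmetric profile, and a gain that is exponential in the inverse tilt of a layer appear for IPM in \cite{Zh}. We need a cascade that can be attached to a solution of which only one trajectory is under control, so we give a complete proof, running it backwards in time.

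Section \ref{sec2} contains the a priori bounds, and Section \ref{sec3} describes the solution obtained by adding one wave. The control theorem is proved in Section \ref{sec4}. In Section \ref{sec5} we iterate and pass to the limit.

\begin{rem}
The constant $\kappa_0$ plays no role and we drop it. We extend $\trho$ by odd reflection across the walls to $\Omega=\RR\times(\RR/4l\mathbb Z)$. Then \eqref{ipm} becomes
$$
\pat\trho+u\cdot\nabla\trho+\kappa u_2=0,\qquad u=-\PP(\trho e_2),
$$
where $\PP$ is the Leray projector on $\Omega$. Oddness is preserved and implies the wall condition. A solution is \emph{smooth} if $\trho$ is continuous in time with values in every $H^k$. By the standard energy method, smooth solutions exist locally, are unique, and continue as long as $\|\trho\|_{H^4}$ is bounded. If $\rho$ solves \eqref{ipm} on $[0,T]$, so does its \emph{reversal} $-\rho(T-t)$. The proofs are unchanged if $x_1$ is periodic, or if $S$ is replaced by $\RR^2$ or $\mathbb T^2$.

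We always take $T\leq1$. We write $D_t=\pat+u\cdot\nabla$, $(\nabla u)_{ij}=\partial_ju_i$, $(v\otimes y)x=(y\cdot x)v$, and $\|f\|_{W^{1,\infty}}=\max(\|f\|_{L^\infty},\|\nabla f\|_{L^\infty})$. The rotation by $\pi/2$ is $J$.
\end{rem}

\section{A priori bounds}\label{sec2}

\subsection{Motivation and methodology}

Let $X(t,a)$ be the flow of $u$, and let $Z=X-a$ and $F=\nabla X$. Functions of $x$ are evaluated at $x=X(t,a)$ whenever they appear together with functions of $a$. We have $\det F=1$, hence $F^{-T}J=JF$, and $\nabla\rho=F^{-T}\nabla\rho_0$. Darcy's law gives
\begin{equation}\label{hess}
H:=\nabla^2p=-\nabla u-e_2\otimes\nabla\rho,\qquad \pat F=-HF-e_2\otimes\nabla\rho_0 .
\end{equation}
Suppose that we add to the datum a rapid oscillation whose gradient is a vector $g\neq0$. We shall see that this gradient evolves into the vector $\cG$ defined by
\begin{equation}\label{wave}
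Y=FJ^{-1}g,\quad \tau=\frac Y{|Y|},\quad \gamma=\tau_2\,\tau\cdot\nabla\rho,\quad w=\exp\int_0^t\gamma,\quad \cG=wF^{-T}g=wJY .
\end{equation}
Equivalently, $\pat\cG=-(\nabla u)^T\cG+\gamma\cG$ and $\cG(0)=g$. Since $\pat\log|Y|=-H\tau\cdot\tau-\gamma$ by \eqref{hess},
\begin{equation}\label{gain}
|\cG(t)|=|g|\exp\Big(-\int_0^tH\tau\cdot\tau\Big).
\end{equation}

A steep stable layer with a small tilt $\phi$ has a large positive Hessian, and it damps a suitable wave by a factor $e^{-c/\phi}$. An infinite sequence of waves, each damped by the previous one, gives a datum that is not Lipschitz but whose solution is smooth for $t>0$. The reversal of this solution blows up.

The first wave has no predecessor. In the original direction of time, it must be created by a flow that tips over the level curves and amplifies a tiny oscillation by a huge factor, and this flow has to come from data that are small in $W^{1,\infty}$. Three waves whose gradients add up to zero leave $\nabla\rho_0$ unchanged at a point, but they change the strain there, and this can be repeated at smaller and smaller scales. The difficulty is that each wave is deformed by the strain of all the earlier ones. We deal with it in Section \ref{sec4}.

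We need bounds that are polynomial in the frequencies. They follow from a lower bound for $H$.

\begin{defi}
Fix positive numbers $(d_k)_{k\geq1}$. A smooth solution on $[0,T]$ has \emph{size} $M\geq3$ if
$$
H\geq-\log M,\qquad \|\trho(t)\|_{H^4}\leq M\quad(0\leq t\leq T),\qquad \|\trho_0\|_{H^k}\leq d_kM^k\quad(k\geq1).
$$
A quantity is \emph{moderate} if it is bounded by $CM^C$, uniformly on $[0,T]$. Here $C$ may depend on $(d_k)$, $\kappa$, $\Omega$, and on indices such as the number of derivatives involved, but not on $M$, $T$ or the solution.
\end{defi}

Every smooth solution has a size for suitable $(d_k)$, and it then has every larger size.

\subsection{Bounds for the flow}

\begin{lem}\label{L2}
Let $\rho$ have size $M$. Suppose that $V$, $\pat V$, $f$ and $\nabla\pi$ are continuous in time with values in $L^2(\Omega)$, and that
$$
\pat V+HV+F^{-T}\nabla\pi=f,\qquad \dv(F^{-1}V)=0,\qquad V(0)=0 .
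$$
Then $\|V(t)\|_{L^2}\leq M\sup_t\|f\|_{L^2}$.
\end{lem}
\begin{proof}
Multiply by $V$ and integrate in $a$. The term with $\pi$ vanishes, and $HV\cdot V\geq-(\log M)|V|^2$.
\end{proof}

\begin{lem}\label{flow}
If $\rho$ has size $M$, then $\trho$, $u$, $Z$, $\pat Z$ and $X^{-1}-\mathrm{id}$ are moderate in $H^k$ for every $k$.
\end{lem}
\begin{proof}
\textbf{Step 1 (four derivatives):} By \eqref{hess} we have $|F|=|F^{-1}|\leq CM^2$. So the propagator $F(t)F(t')^{-1}$ of the equation $\pat V=\nabla u\,V$ is moderate. Differentiate $\pat Z=u\circ X$. For $1\leq|\beta|\leq4$, the field $\partial^\beta Z$ solves this linear equation with zero datum, and with a source made of products of one derivative of $u$ and derivatives of $X$ of order less than $|\beta|$. As $u$ is moderate in $H^4\cap W^{2,\infty}$, we find successively that $\nabla Z$ and $\nabla^2Z$ are moderate in $L^2\cap L^\infty$, and that $\nabla^3Z$ and $\nabla^4Z$ are moderate in $L^2$.

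\textbf{Step 2 (composition):} For $k\geq3$, inversion of $X$ and composition with $X$ obey bounds in $H^k$ that are polynomial in $\|Z\|_{H^k}$, by the chain rule and the Sobolev inequalities. Moreover,
$$
\trho=\trho_0\circ X^{-1}+\kappa(X^{-1}-\mathrm{id})_2,\qquad u=-\PP(\trho e_2),\qquad \pat Z=u\circ X .
$$
Hence, if $Z$ is moderate in $H^k$, so are all the functions in the statement.

\textbf{Step 3 (induction):} Let $k\geq5$, assume the result in $H^{k-1}$, and let $|\beta|=k$. Put $\tilde p=p+\kappa x_2^2/2$ and
$$
W=\pat Z+(\trho_0-\kappa Z_2)e_2=-\nabla\tilde p\circ X .
$$
Call a term \emph{lower} if it is the product of a derivative of order $i$ of $Z$ and a derivative of order $j$ of $Z$ or $W$, with $i+j=k+1$ and $2\leq i,j\leq k-1$. Lower terms are moderate in $L^2$. If both factors come from $Z$, so are their time derivatives.

The field $F^TW$ is a gradient. Apply $\partial^\beta$ to it. In the terms where at least $k-1$ derivatives fall on $F$, use the identity $(\nabla U)^TV=\nabla(U\cdot V)-(\nabla V)^TU$. Since $-(\nabla W)^T=F^T\nabla^2\tilde p$ and $H=\nabla^2\tilde p-\kappa e_2\otimes e_2$, we obtain
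$$
F^T\big(\pat\partial^\beta Z+H\partial^\beta Z+\partial^\beta\trho_0\,e_2\big)+\nabla\pi=\text{a sum of lower terms}.
$$
Next, apply $\partial^\beta$ to $\det F=1$. By Piola's identity, $\dv(F^{-1}\partial^\beta Z)$ is a combination of the Jacobians of the pairs $(\partial^{\beta'}Z_1,\partial^{\beta-\beta'}Z_2)$ with $0<\beta'<\beta$. Write each Jacobian as a divergence, leaving the inner derivative on the factor of lower order. This gives $\dv(F^{-1}\partial^\beta Z)=\dv h$, where $h$ is a sum of lower terms involving only $Z$.

Thus $V=\partial^\beta Z-Fh$ satisfies the hypotheses of Lemma \ref{L2} with a moderate source. So $Z$ is moderate in $H^k$, and Step 2 closes the induction.
\end{proof}

\subsection{Bounds for the linearized equation}

\begin{lem}\label{linear}
Let $\rho$ have size $M$, let $f$ be continuous in time with values in $H^\infty$, and let $\theta$ be the solution of
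$$
D_t\theta+v\cdot\nabla\rho=f,\qquad v=-\PP(\theta e_2),\qquad\theta(0)=0 .
$$
For every $k\geq0$, $\sup_t\|\theta\|_{H^k}$ is at most a moderate multiple of $\sup_t\|f\|_{H^k}$.
\end{lem}
\begin{proof}
Let $U=\int_0^tF^{-1}(v\circ X)$ and $h=\int_0^tf\circ X$. Then $\dv U=0$ and $\theta\circ X=h-U\cdot\nabla\rho_0$. Since $v+\theta e_2$ is a gradient,
\begin{equation}\label{U}
F^TF\,\pat U-(\nabla\rho_0\cdot U)F^Te_2+\nabla\pi=-hF^Te_2 .
\end{equation}
Let $|\beta|=k$ and $V=F\partial^\beta U$. By \eqref{hess},
$$
\pat V+HV=F\pat\partial^\beta U-(\nabla\rho_0\cdot\partial^\beta U)e_2 .
$$
Applying $\partial^\beta$ to \eqref{U}, we see that $V$ satisfies the hypotheses of Lemma \ref{L2}. By Lemma \ref{flow}, the source is bounded by a moderate multiple of $\|h\|_{H^k}+\|U\|_{H^{k-1}}+\|\pat U\|_{H^{k-1}}$, where the last two terms are absent if $k=0$. These two terms are at most moderate multiples of $\sup_t\|\theta\|_{H^{k-1}}$. The result follows by induction on $k$.
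\end{proof}

\section{Existence for the perturbed solution}\label{sec3}

Fix an interior point $a_0$. We call $X(t,a_0)$ the \emph{central particle}, and we write $G(t)$, $D(t)$, $H(t)$ and $\cG(t)$ for the values of $\nabla\rho$, $\nabla u$, $H$ and $\cG$ on it.

Let $\rho$ have size $M$ and let $0<|g|\leq M$. By \eqref{gain}, $|\cG|\leq M^2$. By Lemma \ref{flow}, $w$ and the derivatives of $\log w$ are moderate, and $|\nabla_a\cG|/|\cG|$ is moderate. Hence there is a constant $C_1$ such that
\begin{equation}\label{ball}
|\cG(t,a)-\cG(t)|\leq M^{-3}|\cG(t)|\qquad\text{for }|a-a_0|\leq\ell:=M^{-C_1}.
\end{equation}
Fix $\chi\in C_c^\infty(B(0,1))$ with $0\leq\chi\leq1=\chi(0)$. Let $\Phi$ be an odd, $1$-periodic function with
$$
\Phi'(0)=1,\qquad -M^{-3}\leq\Phi'\leq1,\qquad\|\Phi\|_{C^k}\leq C_kM^{3k}.
$$
One obtains $\Phi'$ from a fixed even bump, rescaled to width $M^{-3}$, by subtracting its mean and normalizing. We define
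\begin{equation}\label{datum}
\Lambda=M^{\log M},\qquad
\theta_0(a)=\frac{|g|}{\Lambda}\,\chi\Big(\frac{a-a_0}{\ell}\Big)\,\Phi\Big(\Lambda\frac g{|g|}\cdot(a-a_0)\Big).
\end{equation}
Then $\nabla\theta_0(a_0)=g$. In the strip, $\theta_0$ is accompanied by its odd mirror image. For large $M$ the two have disjoint supports and are expanded in the same way, so we do not display the second.

Once $\Lambda\geq\max(M^3,1/\ell)$, we have $\|\theta_0\|_{H^k}\leq c_k\Lambda^{2k}$ with universal constants $c_k$. From now on we take $d_k\geq c_k$. We write $\cO(\Lambda^j)$ for a quantity bounded by a moderate multiple of $\Lambda^j$. Any moderate quantity is smaller than any fixed positive power of $\Lambda$ when $M$ is large.

\begin{prop}\label{onewave}
There are numbers $M_*$ and $M_*(k)$, depending only on $(d_k)$, $\kappa$, $\Omega$, $a_0$ and $k$, with the following property. Let $\rho$ have size $M\geq M_*$, let $0<|g|\leq M$, and assume that $\cG_2(t)\leq\log M$ on $[0,T]$. Then the solution $\rho'$ with datum $\rho_0+\theta_0$ exists on $[0,T]$ and has size $\Lambda^4$. Moreover:
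\begin{enumerate}
\item[(a)] $\|\rho'-\rho\|_{L^\infty}=\cO(\Lambda^{-1})$ and $\|\nabla\rho'(t)-\nabla\rho(t)\|_{L^\infty}\leq2|\cG(t)|+\cO(\Lambda^{-1})$.
\item[(b)] On the central particle of $\rho'$, up to errors $\cO(\Lambda^{-1})$,
$$
G'=G+\cG,\qquad D'=D-\tau_2\,\tau\otimes\cG,\qquad H'=H-\cG_2\frac{\cG\otimes\cG}{|\cG|^2}.
$$
\item[(c)] If $M\geq M_*(k)$, then $\|\rho'(t)-\rho(t)\|_{H^k}\leq\Lambda^{-1}+\Lambda^k|\cG(t)|$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1 (profiles):} On the image of the ball in \eqref{ball}, define
$$
\Psi(t,X(t,a))=\frac g{|g|}\cdot(a-a_0),\qquad \xi=\nabla\Psi=\frac{F^{-T}g}{|g|}.
$$
Then $D_t\Psi=0$ and $\xi\cdot\tau=0$. Both $|\xi|$ and $1/|\xi|$ are moderate.

A \emph{profile} is a function $f(t,x,s)$ that is $1$-periodic in $s$. We write $\langle f\rangle$ for its mean in $s$, and we put $f^\sharp=f-\langle f\rangle$ and $[f]=f(t,x,\Lambda\Psi)$. Let $\cM$ be the class of functions of $(t,x)$ that are moderate in every $H^k$. Let $\cW$ be the class of profiles $|g|wf_0$, where $f_0$ is supported where $\chi((a-a_0)/\ell)$ is, and all derivatives of $f_0$ in $(x,s)$ are moderate in $L^\infty$.

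The class $\cW$ is closed under derivatives in $(x,s)$, under products, under multiplication by functions with moderate derivatives, under $f\mapsto f^\sharp$, and under $\partial_s^{-1}$ on profiles of mean zero. Means of its elements lie in $\cM$. Since $D_tw=\gamma w$, it is also closed under solving $D_t\theta-\gamma\theta=f$ with $\theta(0)=0$.

Let $f\in\cW$ be vector valued with $\langle f\rangle=0$. Put $\psi=\partial_s^{-1}(f\cdot J\xi)/|\xi|^2$ and $\pi=\partial_s^{-1}(f\cdot\xi)/|\xi|^2$. Then
$$
\Lambda[f]=J\nabla[\psi]+\nabla[\pi]-[J\nabla\psi+\nabla\pi],
$$
and therefore
$$
\PP[f]=[(f\cdot\tau)\tau]+\Lambda^{-1}[J\nabla\psi]-\Lambda^{-1}\PP[J\nabla\psi+\nabla\pi].
$$
Iterating, we find linear maps $P_j$ on the mean zero part of $\cW$, with $P_0f=(f\cdot\tau)\tau$, such that for all $n$ and $k$
\begin{equation}\label{proj}
\Big\|\PP[f]-\sum_{j=0}^n\Lambda^{-j}[P_jf]\Big\|_{H^k}=\cO(\Lambda^{k-n-1}).
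\end{equation}

\textbf{Step 2 (an approximate solution):} Given $N\geq4$, we look for
$$
\rho^{ap}=\rho+\sum_{j=1}^N\Lambda^{-j}[\theta_j],\qquad \langle\theta_j\rangle\in\cM,\quad\theta_j^\sharp\in\cW .
$$
By \eqref{proj}, its Darcy velocity is $u^{ap}=u+\sum_{j=1}^N\Lambda^{-j}[v_j]$ up to an error $\cO(\Lambda^{k-N-1})$ in $H^k$, where
$$
v_j=-\PP(\langle\theta_j\rangle e_2)-\sum_{i\leq j}P_{j-i}(\theta_i^\sharp e_2).
$$
The coefficient of $\Lambda^{-j}$ in the transport equation vanishes if
\begin{equation}\label{hier}
D_t\theta_j+v_j\cdot\nabla\rho+\sum_{i+i'=j}v_i\cdot\nabla\theta_{i'}+\sum_{i+i'=j+1}(v_i\cdot\xi)\,\partial_s\theta_{i'}=0 .
\end{equation}
For $j=1$ we take $\theta_1=|g|w\,\chi((a-a_0)/\ell)\,\Phi(s)$. Then $v_1=-\theta_1\tau_2\tau$ is orthogonal to $\xi$, and \eqref{hier} holds. For $j\geq2$, equation \eqref{hier} takes the form
$$
D_t\theta_j+\langle v_j\rangle\cdot\nabla\rho-\gamma\theta_j^\sharp+(\langle v_j\rangle\cdot\xi)\,\partial_s\theta_1=f_j ,
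$$
where $f_j\in\cM+\cW$ depends only on $\theta_1,\dots,\theta_{j-1}$. We impose $\theta_j(0)=0$. The mean of this equation is the problem in Lemma \ref{linear}, and it gives $\langle\theta_j\rangle\in\cM$. The remaining part then gives $\theta_j^\sharp\in\cW$ by Step 1.

Thus $\rho^{ap}(0)=\rho_0+\theta_0$, and the residual $r=\pat\rho^{ap}+u^{ap}\cdot\nabla\rho^{ap}$ is $\cO(\Lambda^{-N-1})$ in $L^2$. Let
$$
m(a)=\chi\Big(\frac{a-a_0}{\ell}\Big)\,\Phi'\Big(\Lambda\frac g{|g|}\cdot(a-a_0)\Big)\in[-M^{-3},1].
$$
Since $e_2-\tau_2\tau=\cG_2\cG/|\cG|^2$, we have, up to errors $\cO(\Lambda^{-1})$ in $L^\infty$,
\begin{equation}\label{lead}
\nabla\rho^{ap}=\nabla\rho+m\cG,\qquad\nabla u^{ap}=\nabla u-m\tau_2\,\tau\otimes\cG,\qquad
H^{ap}=H-m\cG_2\frac{\cG\otimes\cG}{|\cG|^2}.
\end{equation}
By \eqref{ball}, the hypothesis on $\cG_2$ and the bound $|\cG|\leq M^2$, we have $m\cG_2\leq\log M+1/M$. Hence $H^{ap}\geq-3\log M$ for large $M$. Also $\|\trho^{ap}\|_{H^k}\leq\Lambda^k/2$ for each $k\geq1$, if $M$ is large in terms of $N$ and $k$.

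\textbf{Step 3 (the exact solution):} Choose $q\geq2$ so that, for solutions of size $\Lambda^4$ with $M$ large, the factor in Lemma \ref{linear} for $k=0$ is at most $\Lambda^{q-1}$. This $q$ does not depend on $N$. Let $e=\rho'-\rho^{ap}$, so that $e(0)=0$. Consider an interval $[0,T']$ on which $\rho'$ exists and $\|e\|_{H^4}\leq\Lambda^{-q}$.

On this interval $\rho'$ has size $\Lambda^4$, by Step 2 and because $d_kM^k+c_k\Lambda^{2k}\leq d_k\Lambda^{4k}$. So Lemma \ref{flow} gives $\|e\|_{H^{2k}}\leq\Lambda^{q_k}$ for large $M$, with $q_k$ independent of $N$. With $v=-\PP(ee_2)$, the error solves
$$
\pat e+u'\cdot\nabla e+v\cdot\nabla\rho'=v\cdot\nabla e-r .
$$
Lemma \ref{linear}, applied to $\rho'$, yields
$$
\sup_t\|e\|_{L^2}\leq\Lambda^{q-1}\Big(C\Lambda^{-q}\sup_t\|e\|_{L^2}+\sup_t\|r\|_{L^2}\Big).
$$
Hence $\sup_t\|e\|_{L^2}\leq\Lambda^{q-N}$ for large $M$. Given $k\geq4$, take $N\geq q_k+3q+4$. By interpolation,
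\begin{equation}\label{err}
\|e\|_{H^k}\leq C\|e\|_{L^2}^{1/2}\|e\|_{H^{2k}}^{1/2}\leq\Lambda^{-q-1}
\end{equation}
for $M$ large in terms of $k$. This improves the assumed bound. By continuation, $\rho'$ exists on $[0,T]$, has size $\Lambda^4$, and satisfies \eqref{err} there.

With $k=4$, \eqref{lead} and \eqref{ball} give (a). For (c), observe that the means contribute $\cO(\Lambda^{-2})$ to the $H^k$ norm, because $\langle\theta_1\rangle=0$. The oscillating terms contribute $\cO(\Lambda^{k-1})|\cG(t)|$, because $|g|w=|\cG|/|\xi|$.

\textbf{Step 4 (the central particle):} Define $a(t)$ by $X(t,a(t))=X'(t,a_0)$. Then $\dot a=F^{-1}(u'-u)$, and $u'-u=\Lambda^{-1}[v_1]+\cO(\Lambda^{-2})$. Hence $a(t)-a_0=\cO(\Lambda^{-1})$. Since $v_1\cdot\xi=0$, we also have
$$
\frac g{|g|}\cdot\dot a=\xi\cdot(u'-u)=\cO(\Lambda^{-2}).
$$
Therefore $m(a(t))=1+\cO(\Lambda^{-1})$. The other functions on the right-hand sides of \eqref{lead} have moderate gradients, and (b) follows.
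\end{proof}

\section{Control of the strain}\label{sec4}

In this section $\rho_*$, $\epsilon$ and $a_0$ are fixed, and $G_*=\nabla\rho_*(a_0)$. We identify $\RR^2$ with $\CC$, so that $J$ is multiplication by $i$.

The matrix $D$ has trace zero, and the vorticity is $-\partial_1\rho$. So, on the central particle,
\begin{equation}\label{hist}
Dy=\sigma\bar y-\tfrac i2G_1y\quad(y\in\CC),\qquad \dot F=DF,\quad F(0)=I,\qquad G=F^{-T}G_0,
\end{equation}
where $\sigma(t)\in\CC$ is the \emph{strain} and $G_0=G(0)$. We call any pair $(G_0,\sigma)\in\CC\times C([0,T];\CC)$ a \emph{history}. For every history, \eqref{hist} has a unique solution on $[0,T]$, since $|F|\leq\exp\int|\sigma|$. Together with \eqref{hess} and \eqref{wave}, it defines $D$, $G$, $H$ and $\cG$, and these depend continuously on the history.

The coefficient of $\bar x$ in $(v\otimes y)x$ is $vy/2$. So, by Proposition \ref{onewave}(b), a wave with initial gradient $g$ changes the strain by
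\begin{equation}\label{Theta}
\Theta_g=-\frac i4\Big(\cG+\frac{\cG^2}{\bar\cG}\Big)=-\frac w4\,(Y-\bar Y)\frac Y{\bar Y}.
\end{equation}
Note that $\Theta_{cg}=c\Theta_g$ for real $c$. We put $\Theta_0=0$.

Consider the smooth solutions on $[0,T]$ whose data are admissible and satisfy $\rho_0-\rho_*\in H^\infty$ and $\|\rho_0-\rho_*\|_{W^{1,\infty}}<\epsilon$. Let $\cR_T$ be the closure of the set of their histories.

\begin{lem}\label{invar}
Let $(G_0,\sigma)\in\cR_T$, and let $G_0$ and $G_0+g$ lie in the ball $B(G_*,\epsilon)$. Then $(G_0+g,\sigma+\Theta_g)\in\cR_T$.
\end{lem}
\begin{proof}
By continuity, we may assume that $(G_0,\sigma)$ is the history of one of the solutions above. Apply Proposition \ref{onewave} to this fixed solution and let $M\to\infty$. The hypotheses hold for large $M$, and the new histories converge to $(G_0+g,\sigma+\Theta_g)$.

It remains to check the constraint on the datum. We have $\|\theta_0\|_{L^\infty}\to0$, and the support of $\theta_0$ shrinks to $a_0$. On this support,
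$$
\nabla(\rho_0+\theta_0-\rho_*)=G_0+mg-G_*+o(1),\qquad -M^{-3}\leq m\leq1 .
$$
Since the ball is convex, the constraint holds for large $M$.
\end{proof}

Write $G_*=b\,iR_0$ with $b\geq0$ and $|R_0|=1$. For a history $(G_*,\sigma)$, put
$$
R=FR_0,\qquad Q=F(iR_0),\qquad \mu=-\dot R/R .
$$
Then $G=b\,iR$, so $R$ is a material vector tangent to the level curve. Also $\Imag(Q\bar R)=\det F=1$. We define
$$
\cU_T=\{\sigma\in C([0,T];\CC):\ \Real\mu>b\text{ on }[0,T]\}.
$$
Any continuous $\mu$ determines $\sigma$, through
\begin{equation}\label{mu}
R=R_0\exp\Big(-\int_0^t\mu\Big),\qquad\sigma=-\Big(\mu+\frac i2\,b\Imag R\Big)\frac R{\bar R}.
\end{equation}
Thus $\cU_T$ is open, and it is connected, being the continuous image of a convex set.

\begin{lem}\label{dense}
Let $\sigma\in\cU_T$, and compute $\Theta_g$ from the history $(G_*,\sigma)$. The real linear span of the pairs $(g,\Theta_g)$, $g\in\CC$, is dense in $\CC\times C([0,T];\CC)$.
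\end{lem}
\begin{proof}
By the Hahn--Banach and Riesz theorems, it suffices to prove the following. If a vector $\lambda$ and a complex measure $\nu$ on $[0,T]$ satisfy
$$
\lambda\cdot g+\Real\int\Theta_g\,d\nu=0\qquad\text{for all }g,
$$
then both vanish.

\textbf{Step 1 (complex directions):} Take $g=i(iR_0+zR_0)$ with $z\in\RR$. Then $Y=Q+zR$ and $Y\cdot G=b$. Put $\zeta=-Q/R$ and define, now for complex $z$,
$$
Y=R\,(z-\zeta),\qquad Y^*=\bar R\,(z-\bar\zeta),\qquad\gamma=\frac b{2i}\Big(\frac1{Y^*}-\frac1Y\Big),\qquad w=\exp\int_0^t\gamma,
$$
$$
d\mathcal N(t,z)=(Y-Y^*)\Big(\frac Y{Y^*}\,d\nu-\frac{Y^*}Y\,d\bar\nu\Big).
$$
For real $z$ we have $Y^*=\bar Y$, and $\gamma$ and $w$ agree with \eqref{wave}. By \eqref{Theta}, the hypothesis says that
\begin{equation}\label{ann}
\int_{[0,T]}w(t,z)\,d\mathcal N(t,z)=P(z)
\end{equation}
for real $z$, where $P(z)=8\lambda\cdot g$ is a polynomial of degree at most one.

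The curve $\zeta$ is $C^1$ and $\Imag\zeta=-|R|^{-2}$. Since $\Real\mu>b$, we have $|R|\leq1$ and
\begin{equation}\label{mono}
-\frac d{dt}\Imag\zeta=\frac{2\Real\mu}{|R|^2}>\frac{2b}{|R|}\geq0 .
\end{equation}
For an interval $I$, let $K_I=\zeta(I)\cup\bar\zeta(I)$. The compact set $K_{[0,T]}$ misses the real axis and meets each horizontal line at most once, so its complement is connected. Both sides of \eqref{ann} are holomorphic in this complement, and therefore \eqref{ann} holds there.

\textbf{Step 2 (cutting the curve):} For $0\leq t\leq T$, let
\begin{equation}\label{Udef}
U(t,z)=\int_{(t,T]}\frac{w(t',z)}{w(t,z)}\,d\mathcal N(t',z)=\frac{P(z)}{w(t,z)}-\int_{[0,t]}\frac{w(t',z)}{w(t,z)}\,d\mathcal N(t',z).
\end{equation}
The first expression is holomorphic off $K_{[t,T]}$, and the second off $K_{[0,t]}$. Hence $U(t,\cdot)$ is holomorphic except at the two points $\zeta(t)$ and $\bar\zeta(t)$. It is $O(|z|)$ at infinity.

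For almost every $t\in(0,T)$ there is a constant $C$ with $|\nu|([t-s,t+s])\leq Cs$ for all $s>0$. We claim that for such $t$ both singularities are removable. We treat $\zeta(t)$; the other point is handled in the same way.

Let $r=|z-\zeta(t)|$ be small. We use the first expression in \eqref{Udef} if $\Imag z\geq\Imag\zeta(t)$, and the second otherwise. For $t'$ in the corresponding interval, let $h(t')=|\Imag\zeta(t')-\Imag\zeta(t)|$, which is comparable to $|t'-t|$. By \eqref{mono} we have $|z-\zeta(t')|\geq h$. We also have $|z-\zeta(t')|\geq r-Ch$. Therefore $|z-\zeta(t')|\geq\max(h,cr)$, and \eqref{mono} gives
$$
|\gamma(t',z)|\leq\frac{b}{2|R|\,|z-\zeta(t')|}+C\leq\frac{|\dot h|}{4\max(h,cr)}+C .
$$
The integral of $|\gamma|$ over that interval is thus at most $\frac14\log(1/r)+C$. Consequently
$$
|U(t,z)|\leq Cr^{-1/4}\Big(1+\int\frac{d|\nu|(t')}{\max(h(t'),cr)}\Big)\leq Cr^{-1/4}\log(1/r),
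$$
which proves the claim.

By Liouville's theorem, $U(t,\cdot)$ is a polynomial of degree at most one for almost every $t$. For real $z$, the function $U(\cdot,z)$ is right continuous and $U(T,z)=0$. So the same conclusion holds for every $t\in[0,T]$.

\textbf{Step 3 (conclusion):} Set $U(0^-,z)=P(z)$. For real $z$, \eqref{Udef} gives $-dU=\gamma U\,dt+d\mathcal N$ as measures on $[0,T]$. Multiplying by $YY^*$, we get
$$
-YY^*\,dU=(Y-Y^*)\Big(\frac b{2i}\,U\,dt+Y^2\,d\nu-(Y^*)^2\,d\bar\nu\Big).
$$
Both sides are polynomials in $z$ whose coefficients are measures in $t$. We may therefore substitute the continuous function $z=\bar\zeta(t)$. For this choice $Y^*=0$, while $Y$ is bounded away from zero. Hence
$$
Y^2\,d\nu=-\frac b{2i}\,U(t,\bar\zeta(t))\,dt .
$$
With $n(t)=|U(t,0)|+|U(t,1)|$, this shows that $d|\nu|\leq Cn(t)\,dt$. On the other hand, \eqref{Udef} gives
$$
n(t)\leq C|\nu|((t,T])\leq C\int_t^Tn .
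$$
By Gronwall's inequality, $n=0$. So $\nu=0$, then $P=0$ by \eqref{ann}, and finally $\lambda=0$.
\end{proof}

\begin{prop}\label{control}
For every sufficiently small $T>0$, we have $(G_*,\sigma)\in\cR_T$ for all $\sigma\in\cU_T$.
\end{prop}
\begin{proof}
Let $E_T=\{\sigma:(G_*,\sigma)\in\cR_T\}$, which is a closed set.

\textbf{Step 1 ($E_T$ meets $\cU_T$):} Start from the solution with datum $\rho_*$, on some interval $[0,T_*]$. Apply Lemma \ref{invar} three times, with $g_j=\frac\epsilon2e^{i(\vartheta+2\pi j/3)}$ for $j=0,1,2$. The initial gradient returns to $G_*$. By \eqref{Theta}, the value $\sigma(0)$ changes by
$$
-\frac i4\sum_j\frac{g_j^2}{\bar g_j}=-\frac{3i\epsilon}{8}\,e^{3i\vartheta}.
$$
Choosing $\vartheta$ and repeating finitely many times, we reach an element of $E_{T_*}$ with $\Real\mu(0)=-\Real(\sigma(0)\bar R_0/R_0)>b$. For all small $T$, its restriction to $[0,T]$ belongs to $E_T\cap\cU_T$.

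\textbf{Step 2 (motion in any direction):} Let $\sigma\in E_T\cap\cU_T$ and $0\neq h\in C([0,T];\CC)$. By Lemma \ref{dense}, there are finitely many $g_j$ with
$$
\sum_jg_j=0,\qquad\Big\|\sum_j\Theta_{g_j}-h\Big\|<\frac{\|h\|}{10}.
$$
(The lemma makes the first sum as small as we wish, and one more small vector cancels it.) For small $s>0$, apply Lemma \ref{invar} successively with the vectors $sg_j$. Since $\Theta_g$ depends continuously on the history, we obtain $\sigma_s\in E_T$ with $\sigma_s=\sigma+s\sum_j\Theta_{g_j}+o(s)$. Hence
\begin{equation}\label{move}
\|\sigma_s-\sigma-sh\|\leq s\|h\|/10\qquad\text{for all small }s>0 .
\end{equation}

\textbf{Step 3 (connectedness):} Let $B\subset\cU_T$ be a closed ball with center $\sigma^*$ that meets $E_T$. We show that $\sigma^*\in E_T$. The metric space $B\cap E_T$ is complete. By Ekeland's variational principle \cite{Ek}, it contains a point $\sigma$ such that
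$$
\|\sigma'-\sigma^*\|\geq\|\sigma-\sigma^*\|-\tfrac12\|\sigma'-\sigma\|\qquad\text{for all }\sigma'\in B\cap E_T .
$$
Suppose that $h=\sigma^*-\sigma\neq0$. By \eqref{move},
$$
\|\sigma_s-\sigma^*\|\leq\big(1-\tfrac9{10}s\big)\|h\|,\qquad\|\sigma_s-\sigma\|\leq\tfrac{11}{10}s\|h\| .
$$
So $\sigma_s\in B\cap E_T$, and it violates the inequality above. Hence $\sigma^*=\sigma\in E_T$.

It follows that $E_T\cap\cU_T$ is open. It is also nonempty and closed in the connected set $\cU_T$, so it equals $\cU_T$.
\end{proof}

\section{Convergence of the perturbed solutions}\label{sec5}

Let $\tau_\phi=(\cos\phi,\sin\phi)$ and $n_\phi=J\tau_\phi=(-\sin\phi,\cos\phi)$. We denote by $H_-(t)$ the least number $K\geq0$ with $H(t)\geq-K$.

\begin{defi}\label{prep}
A smooth solution on $[0,T]$ is \emph{$\phi$-prepared} if $2\phi^8\leq T$ and, on its central particle,
\begin{enumerate}
\item[(i)] $|D|+|G|\leq\phi^{-1}$ on $[0,2\phi^8]$;
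\item[(ii)] $\int_0^TH_-\,dt\leq\phi^{-1/2}$;
\item[(iii)] the vector $\cG$ with $\cG(0)=-\phi^{-10}n_\phi$ satisfies $\cG_2\leq\phi$ on $[0,T]$ and $|\cG(T)|\leq\phi$.
\end{enumerate}
\end{defi}

This definition says nothing about the size of the solution. That is essential, because Proposition \ref{control} gives no information about it.

\begin{lem}\label{start}
Let $T$ be as in Proposition \ref{control}. For arbitrarily small $\phi>0$, there is a smooth solution on $[0,T]$ whose datum is admissible, with $\rho_0-\rho_*\in H^\infty$ and $\|\rho_0-\rho_*\|_{W^{1,\infty}}<\epsilon$, and whose reversal is $\phi$-prepared. The central particle of the reversal is the one that starts at $X(T,a_0)$.
\end{lem}
\begin{proof}
Reversal replaces $D(t)$, $G(t)$, $H(t)$ and $\cG(t)$ by the negatives of their values at time $T-t$. So the conditions of Definition \ref{prep} for the reversal involve only the history of the original solution, and they depend continuously on it. By Proposition \ref{control}, it is enough to find $\sigma\in\cU_T$ and $\phi$ such that
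\begin{gather}
|D|+|G|\leq\frac1{2\phi},\qquad\int_0^T|H|\,dt\leq\frac1{2\sqrt\phi},\label{need1}\\
\cG(T)=\phi^{-10}n_\phi,\qquad \cG_2\geq-\frac\phi2,\qquad|\cG(0)|\leq\frac\phi2,\label{need2}
\end{gather}
for a suitable choice of $\cG(0)$.

Let $\lambda$ be large, and put $\phi_*=\lambda^{-3}$. Choose a smooth real function $\vartheta$ that is constant on $[1,\infty)$, with $\vartheta(0)=0$, $|\vartheta'|\leq C$ and $R_0e^{i\vartheta(1)}=n_{\phi_*}$. Define $\sigma$ by \eqref{mu}, with
$$
R(t)=R_0\exp\big(-\lambda t+i\vartheta(\lambda t)\big).
$$
In words, the level curve is first made almost vertical and is then contracted. We have $\Real\mu=\lambda>b$, so $\sigma\in\cU_T$. Moreover $|G|=be^{-\lambda t}$ and $|D|+|H|\leq C\lambda$. In particular $|\log w|\leq\int|G|\leq1$ for every wave.

For $t\geq1/\lambda$ we have $Dn_{\phi_*}=-\lambda n_{\phi_*}$. The trace and the vorticity of $D$ then give $D\tau_{\phi_*}=\lambda\tau_{\phi_*}-G_1n_{\phi_*}$. Let $y$ solve $\dot y=Dy$ with $y(1/\lambda)=\tau_{\phi_*}$. Then $|y|\leq C$ on $[0,1/\lambda]$. For $t\geq1/\lambda$, writing $y=\alpha\tau_{\phi_*}+\beta n_{\phi_*}$, we find
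$$
\alpha=e^{\lambda t-1},\qquad\dot\beta=-\lambda\beta-G_1\alpha,\qquad|\beta|\leq b/\lambda\leq1 .
$$
So $y_1>0$ on $[1/\lambda,T]$, and $y(T)/|y(T)|=\tau_\phi$ with $\phi=\lambda^{-3}+O(e^{-\lambda T})$. With this $\phi$, \eqref{need1} holds for large $\lambda$.

Take $\cG=c\,wJy$, where $c>0$ is chosen so that $|\cG(T)|=\phi^{-10}$. Then $c\leq C\lambda^{30}e^{-\lambda T}$, so $|\cG|\leq\phi/2$ on $[0,1/\lambda]$. At later times $\cG_2=cwy_1>0$. This proves \eqref{need2}.
\end{proof}

From now on we enlarge $M_*$ so that the errors in Proposition \ref{onewave}(a) and (b) are at most $1/M$.

\begin{lem}\label{step}
Let $\phi$ be smaller than a suitable absolute constant. Let $\rho$ be $\phi$-prepared, with size $M\geq\max(M_*,\phi^{-10})$. Then Proposition \ref{onewave} applies with $g=-\phi^{-10}n_\phi$, and the resulting solution $\rho'$ is $\phi'$-prepared, where $\phi'=\exp(-\phi^{-1/4})$. Moreover, the vector $\cG'$ in condition (iii) for $\rho'$ satisfies
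\begin{equation}\label{damp}
|\cG'(t)|\leq e^{-1/(5\phi)}\qquad\text{for }2\phi^8\leq t\leq T .
\end{equation}
\end{lem}
\begin{proof}
The proposition applies by (iii). Put $A=\phi^{-10}$. By (i), $|\dot\cG|\leq C\phi^{-1}|\cG|$ on $[0,2\phi^8]$, so $\cG=-An_\phi+O(\phi^{-3})$ there. By Proposition \ref{onewave}(b), on this interval and up to errors $O(\phi^{-3})$,
\begin{equation}\label{layer}
G'=-An_\phi,\qquad D'=A\sin\phi\;\tau_\phi\otimes n_\phi,\qquad H'=A\cos\phi\;n_\phi\otimes n_\phi .
\end{equation}
This gives (i) for $\rho'$ and $\phi'$. On all of $[0,T]$ we have $H'\geq H-2\phi$, by (iii). Hence
\begin{equation}\label{Hminus}
\int_0^TH'_-\,dt\leq2\phi^{-1/2},
\end{equation}
which gives (ii).

For (iii), write $\cG'=-(\phi')^{-10}w'Jy$, where $\dot y=D'y$ and $y(0)=\tau_{\phi'}$. Let $y=\alpha\tau_\phi+\beta n_\phi$. Initially $\alpha=1+O(\phi^2)$ and $\beta=-\phi+O(\phi^3)$. As long as $t\leq2\phi^8$ and $|y|\leq2$, \eqref{layer} gives
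$$
\dot\beta=O(\phi^{-3}),\qquad\dot\alpha=A\beta\sin\phi+O(\phi^{-3}).
$$
Therefore
$$
\beta=-\phi+O(\phi^3),\qquad\dot\alpha=-\phi^{-8}\big(1+O(\phi^2)\big).
$$
In particular the bound $|y|\leq2$ persists on $[0,2\phi^8]$, and $\alpha$ decreases to zero at some time $t_0<2\phi^8$.

For $t\leq t_0$ we have $y_1=\alpha\cos\phi-\beta\sin\phi>0$, so $\cG'_2<0$. The time interval on which $0\leq\alpha\leq\phi$ ends at $t_0$ and has length $\phi^9(1+O(\phi^2))$. On it,
$$
\frac{H'y\cdot y}{|y|^2}=A\cos\phi\,\frac{\beta^2}{\alpha^2+\beta^2}+O(\phi^{-3})\geq\frac25A .
$$
This interval thus contributes at least $1/(3\phi)$ to the integral in \eqref{gain}. We bound the rest of that integral from below by \eqref{Hminus}. For $t_0\leq t\leq T$ we get
$$
|\cG'(t)|\leq\exp\Big(10\phi^{-1/4}-\frac1{3\phi}+2\phi^{-1/2}\Big)\leq e^{-1/(5\phi)}\leq\phi' .
$$
This proves (iii) and \eqref{damp}.
\end{proof}

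\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1 (the sequence):} Apply Lemma \ref{start} with $\epsilon/2$ in place of $\epsilon$. Let $\rho^0$ be the reversed solution. It is $\phi_0$-prepared, with $\phi_0$ as small as we wish, and
\begin{equation}\label{close0}
\|\rho^0(T)+\rho_*\|_{W^{1,\infty}}<\epsilon/2 .
\end{equation}
Let $x_*$ be the initial position of its central particle, which is an interior point. Choose $(d_k)$ and $M_0\geq\max(M_*,\phi_0^{-10})$ so that $\rho^0$ has size $M_0$. These constants $d_k$ stay fixed from now on. Define
$$
\phi_{n+1}=\exp(-\phi_n^{-1/4}),\qquad\Lambda_n=M_n^{\log M_n},\qquad M_{n+1}=\max(\Lambda_n^4,\phi_{n+1}^{-10}).
$$
By Lemma \ref{step} we obtain solutions $\rho^n$ on $[0,T]$ that are $\phi_n$-prepared and have size $M_n$. The datum of $\rho^{n+1}$ is that of $\rho^n$ plus a wave \eqref{datum} centered at $x_*$, with frequency $\Lambda_n$.

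\textbf{Step 2 (the damping overtakes the frequencies):} The numbers $L_n=\log M_n$ satisfy
$$
L_{n+1}=\max\big(4L_n^2,\ 10\phi_n^{-1/4}\big).
$$
If the first entry were the larger one for all $n$, we would have $\log L_n\leq C2^n$. This is impossible, because $\phi_{n+1}\leq\phi_n^3$ implies $\log(1/\phi_n)\geq3^n$. So $L_n=10\phi_{n-1}^{-1/4}$ for some $n$. This equality then persists, since $400\phi_{n-1}^{-1/2}\leq10\phi_n^{-1/4}$. Hence
$$
\log\Lambda_n=100\,\phi_{n-1}^{-1/2}\qquad\text{for all large }n .
$$
Fix $k$. By Proposition \ref{onewave}(c) and \eqref{damp}, for all large $n$ and $2\phi_{n-1}^8\leq t\leq T$,
$$
\|\rho^{n+1}(t)-\rho^n(t)\|_{H^k}\leq\Lambda_n^{-1}+\Lambda_n^ke^{-1/(5\phi_{n-1})}\leq2\Lambda_n^{-1}.
$$
Thus $\rho^n-\rho^0$ converges in $C([t_0,T];H^k)$ for all $k$ and all $t_0>0$. The limit $\rho^\infty$ of the $\rho^n$ is a smooth admissible solution on $(0,T]$.

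By Proposition \ref{onewave}(a) and interpolation, $\|\rho^{n+1}-\rho^n\|_{C^\alpha}\leq CM_n^C\Lambda_n^{\alpha-1}$ on $[0,T]$. This is summable for $\alpha<1$, so $\rho^\infty-\rho^0\in C([0,T];C^\alpha)$. Proposition \ref{onewave}(a) and condition (iii) also give
\begin{equation}\label{close1}
\|\rho^\infty(T)-\rho^0(T)\|_{W^{1,\infty}}\leq\sum_{n\geq0}3\phi_n\leq4\phi_0\leq\epsilon/2 .
\end{equation}

\textbf{Step 3 (the singularity):} The supports of the waves shrink to $x_*$, so $\rho^\infty(0)$ is smooth away from $x_*$. By \eqref{layer}, $|\nabla\rho^n(0,x_*)|\geq\phi_{n-1}^{-10}/2$. Since $\rho^n$ has size $M_n$, we have $\|\nabla^2\rho^n(0)\|_{L^\infty}\leq CM_n$. By \eqref{datum},
$$
\|\rho^\infty(0)-\rho^n(0)\|_{L^\infty}\leq CM_n\Lambda_n^{-1}=o(M_n^{-2}).
$$
Consider the difference quotient of $\rho^\infty(0)$ at $x_*$, with step $M_n^{-2}$, in the direction of $\nabla\rho^n(0,x_*)$. It is at least $\phi_{n-1}^{-10}/2-1$ for large $n$. So $\rho^\infty(0)$ is not Lipschitz at $x_*$.

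As $t\to0$, $\rho^\infty(t)$ converges uniformly to $\rho^\infty(0)$. If $\|\nabla\rho^\infty(t)\|_{L^\infty}$ stayed bounded along some sequence $t\to0$, the limit would be Lipschitz. Hence this norm tends to infinity.

Finally, let $\rho(t)=-\rho^\infty(T-t)$. This is a smooth solution on $[0,T)$ with the stated behaviour as $t\to T$. Its datum satisfies $\|\rho_0-\rho_*\|_{W^{1,\infty}}\leq\epsilon$, by \eqref{close0} and \eqref{close1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{muskat}]
Let $L=\|f_0'\|_{L^\infty}$, let $\delta>0$ be small, and let $f$ be a mollification of $f_0$ at scale $\delta$. Let $h$ be smooth and nonincreasing, equal to $\rho_-$ on $(-\infty,-1]$ and to $\rho_+$ on $[1,\infty)$. Put $\rho_\delta=h((x_2-f(x_1))/\delta)$.

Let $\bar\rho$ be the affine function of $x_2$ with the same wall values as $\rho_\delta$, and let $\kappa<0$ be its slope. Take $\eta\in C_c^\infty(\RR)$ with $0\leq\eta\leq1-\delta$, $|\eta'|\leq\delta^2$, and $\eta=1-\delta$ on $[-1/\delta,1/\delta]$. The density
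$$
\rho_*=\bar\rho+\eta(x_1)(\rho_\delta-\bar\rho)
$$
is admissible, because near each wall $\rho_\delta-\bar\rho$ is a linear function that vanishes on the wall.

Apply Theorem \ref{main} with $\epsilon=\delta^2$ and $T<\delta$. For small $\delta$, the resulting datum satisfies
$$
-\partial_2\rho_0\geq\eta\,|\partial_2\rho_\delta|+\tfrac12|\kappa|\delta,\qquad|\partial_1\rho_0|\leq L\eta\,|\partial_2\rho_\delta|+C\delta^2 .
$$
So its level curves are graphs with slope at most $L+C\delta$. As $\delta\to0$, these data converge in $L^1_{loc}$ to the two-fluid density.
\end{proof}

\end{document}
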